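\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Zp}{{\mathbb Z}_{(p)}}
\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}

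\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Chern classes and the LLC]{Chern classes and the local Langlands correspondence for $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a local field of odd characteristic $p$. We extend the dual of the Artin map from first Chern classes to a ring homomorphism defined on all even mod $p$ cohomology of a ramification quotient of the wild inertia group. For every supercuspidal representation of $GL_n(K)$, however wildly ramified, this homomorphism carries the Chern classes of the Langlands parameter to the coefficients of the characteristic polynomial of the Bushnell--Kutzko stratum. For $p\geq5$ the identity holds to half the depth. It follows that, to this precision, every functorial transfer between general linear groups acts on strata through the derivative of the homomorphism of dual groups. The proof rests on a splitting principle: the Grothendieck group of wild inertia is generated by degenerations of sums of characters, with control of the depth.
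\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $K=\bF_q((t))$, where $q$ is a power of an odd prime $p$. In the classification of Bushnell and Kutzko \cite{BK93}, a supercuspidal representation $\pi$ of $GL_n(K)$ is built on a simple stratum $[\fa,l,0,\beta]$, whose main constituent is a matrix $\beta$ generating a field. The local Langlands correspondence \cite{LRS93} attaches to $\pi$ an irreducible representation $\sigma$ of the Weil group $\cW_K$. Any explicit form of the correspondence has to say where $\beta$ is to be found in $\sigma$.

If $\sigma$ is induced from a character of a tamely ramified extension, class field theory extracts $\beta$ from that character \cite{BH05}. Boyarchenko and Weinstein \cite{BW16} realize such cases, for unramified extensions, on affinoids in the Lubin--Tate tower. Their method has since been applied to other families of representations \cite{IT21,Tok20,Oni26} and to other groups \cite{Tak26}, and Cotner and Feng \cite{CF26} compute the inertial parameters of Yu's tame supercuspidals. In the wild case there is no such character: $\sigma$ may be primitive, and $K[\beta]$ may be inseparable. Here Bushnell and Henniart describe the parameters of Swan conductor one, recovering the leading term of $\det\beta$ from local constants \cite{BH14b}. For representations of Carayol type they relate $\beta$ to the ramification filtration of $\sigma$ \cite{BH19}. Local constructions for $n=3,4$ are given in \cite{GL3,GL4}. This article gives an answer that is uniform in $n$ and $\sigma$: the coefficients of the characteristic polynomial of $\beta$ are the Chern classes of $\sigma$.

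\medbreak

Let $T$ be the maximal tamely ramified extension of $K$, with residue field $k$ and valuation $v$ such that $v(t)=1$. Let $P$ be the wild inertia group and $P^u$ its filtration in the upper numbering of $K$. A representation has \emph{depth $<r$} if it is trivial on $P^r$. Fix a rational number $r>0$ with numerator and denominator prime to $p$, and a number $\kappa$ with
\[ 0<\kappa\leq 1/2,\qquad \kappa<1-2/p. \]
For $p\geq5$ one takes $\kappa=1/2$. Define a graded ring
\[ A=\bigoplus_{i\geq0}A^i,\qquad A^i=\frac{\{x\in T : v(x)\geq -ir\}}{\{x\in T : v(x)\geq -ir+\kappa r\}}. \]
Two monic polynomials of degree $n$ are called \emph{congruent} if their coefficients of $X^{n-i}$ agree in $A^i$ for all $i$.

Put $\psi(x)=\exp\bigl(\frac{2\pi\sqrt{-1}}{p}\Tr_{\bF_q/\bF_p}\Res(x\,dt/t)\bigr)$, and $\psi_F=\psi\circ\Tr_{F/K}$ for $F/K$ finite separable. Strata are taken relative to these characters. A character $\chi$ of $P/P^r$ comes from a character of $F^\times$ for some finite $F\subset T$, and there is $b(\chi)\in F$ such that
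\[ \chi(1+x)=\psi_F(b(\chi)x)\qquad\text{for } v(x)>r/2. \]
The map $\chi\mapsto b(\chi)\in A^1$ is dual to the Artin map on these units. A complex representation $\tau$ of $P/P^r$ has Chern classes, whose reductions modulo $p$ we denote by $c_i(\tau)\in H^{2i}(P/P^r,\bF_p)$.

\begin{thma}
There is a homomorphism of graded rings
\[ \rec\colon\bigoplus_{i\geq0}H^{2i}(P/P^r,\bF_p)\longrightarrow A \]
with $\rec(c_1(\chi))=b(\chi)$ for all characters $\chi$, which has the following property. Let $n\geq1$, let $\pi$ be any supercuspidal representation of $GL_n(K)$ of depth $<r$, and let $\sigma$ be its Langlands parameter. Let $[\fa,l,0,\beta]$ be a simple stratum underlying a simple character of $\pi$, with $\beta=0$ in depth zero. Then
\[ \det(X+\beta)\equiv X^n+\rec(c_1(\sigma))X^{n-1}+\dots+\rec(c_n(\sigma)). \]
\end{thma}

The homomorphism $\rec$ is given by a formula on cocycles, which involves only Hasse derivatives on finite extensions of $K$. Neither $GL_n$ nor local constants enter its definition.

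The theorem makes $\det(X+\beta)$ behave like the infinitesimal character of a representation of a real group. Chern classes of tensor constructions are given by universal formulas, so the theorem computes the effect on strata of every algebraic homomorphism between products of general linear groups. This includes Schur functors of degree $\geq p$ (Corollary \ref{c:functoriality}). When $p\geq5$ and the Swan conductor of $\sigma$ is prime to $n$, the theorem yields the character $\psi_\beta$ on which the construction of $\pi$ is based (Corollary \ref{c:carayol}).

\medbreak

The main ingredient of the proof is an analogue of the splitting principle for vector bundles. Fix a prime $\ell\neq p$ and an isomorphism $\ql\cong\bC$. Let $\cG$ be a lisse $\ql$-sheaf on $\bG_m\times\bA^1$ over a finite subfield of $k$. Call the coordinates $(w,z)$, and identify $w$ with $t^{-1/e}$ for some $e$ prime to $p$. For $z\in k$, the monodromy at $w=\infty$ of the fiber over $z$ gives a representation $\cG(z)$ of $P$. We call $\cG$ a \emph{splitting family} if
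\begin{enumerate}[(i)]
\item every fiber is tamely ramified at $w=0$;
\item every $\cG(z)$ has depth $<r$;
\item $\cG(z)$ is a direct sum of characters for all but finitely many $z$.
\end{enumerate}

\begin{thmb}
The Grothendieck group of smooth representations of $P/P^r$ of finite dimension is generated by the representations $\cG(0)$, where $\cG$ runs through the splitting families.
\end{thmb}

We note the limits of these results. Nothing is proved for $p=2$ or for fields of characteristic zero. Theorem A describes the stratum, and not the whole simple character. Its proof uses the existence of the correspondence, and so is not a new proof of it.

\section{Outline of the paper}

Part 1 constructs $\rec$. In the coordinate $s=t^{-r}$, an extension of depth $<r$ is invariant under the translations $s\mapsto s+y$ with $|y|<1$. This is the view of ramification taken in \cite{Del84,AS02}. It turns a cohomology class of $P/P^r$ into a cocycle for the formal additive group. We restrict that cocycle to a very high layer $\alpha_p$ of the Frobenius filtration, where cohomology is periodic, and read off one coefficient. The estimate that makes the result multiplicative is in the spirit of Tate's normalized traces \cite{Tat67}. In degree two one recovers the refined Swan conductor, in a form close to that of \cite{KLS19}.

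Part 2 proves Theorem B. By Laumon's local Fourier transform and Brauer's theorem, it suffices to treat Fourier transforms of direct images $a_*\xi$, where $a$ is a Laurent polynomial and $\xi$ has rank one. Adding to $a$ one suitable monomial $zx^M$ changes the dimension of the main piece to a prime different from $p$, and raises its slope only slightly. The use of the Fourier transform to change the dimension of a wild representation goes back to Laumon and Henniart \cite{Hen88}.

Part 3 compares Chern classes with local constants. Deligne and Henniart \cite{DH81} attach to a wild representation an element which governs the variation of its local constant under twisting. Theorem C (\S\ref{s:constants}) identifies this element, for a suitable twist, with a value of the Chern polynomial. For sums of characters this is immediate. Both sides vary in lisse sheaves along a splitting family, so Theorem B gives the general case. Theorem A then follows from a computation with the Godement--Jacquet functional equation, as in \cite{Bus87}, and from tame lifting \cite{BH96,BH14a}. Characteristic polynomials at half depth also appear, on the automorphic side, in the work of Hu and Nelson \cite{HN23}.

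\part{The reciprocity map in higher degrees}

\section{Cochains for the translation action}

\subsection{Notation}
Fix compatible roots $t^{1/e}$ for $p\nmid e$, and put $s=t^{-r}$. We only use $e$ for which $er\in\bZ$. As $r\in\Zp^\times$, the monomials in $t$ with exponent in $\Zp$ are the $s^a$ with $a\in\Zp$. In this part $R$ is a subfield of $k$ or a polynomial ring in one variable $z$ over such a field. Put
\[ T_R=\bigcup_e R((t^{1/e})),\qquad \cO=\bigcup_e R[[t^{1/e}]], \]
and let $\nu=v/r$, so that $\nu(s^a)=-a$. Taylor expansion $f(s+y)=\sum_j\partial_j(f)y^j$, with $\partial_j s^a=\binom{a}{j}s^{a-j}$, is a ring homomorphism $T_R\to T_R[[y]]$. It satisfies $\nu(\partial_jf)\geq\nu(f)+j$.

\subsection{The complex}
Let $C^n=\bigcup_e R[[t^{1/e},y_1,\dots,y_n]][1/t]$. These rings form a cosimplicial ring, with differential
\begin{multline*}
dg=g(s+y_1;y_2,\dots,y_{n+1})+\sum_{i=1}^n(-1)^ig(s;\dots,y_i+y_{i+1},\dots)\\ +(-1)^{n+1}g(s;y_1,\dots,y_n)
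\end{multline*}
and the usual cup product.

For $N\geq0$, let $\pr_N$ be the operator which keeps the monomials $s^ay^J$ with $a\in p^N\Zp$ and $J\in p^N\bZ^n$, and discards the others. It is linear over its image, which is a subring. It commutes with the cofaces. Indeed, if $a\in p^N\Zp$ then all terms of $(s+y)^a$ are kept, and otherwise none is; the same holds for $(y+y')^j$.

For $g\in C^{2i}$ with $i>0$, define $\lambda_N(g)\in T_R$ to be the coefficient of
\[ (y_1^{p-1}y_2\,y_3^{p-1}y_4\cdots y_{2i-1}^{p-1}y_{2i})^{p^N} \]
in $\pr_N(g)$. Clearly
\begin{equation}\label{e:frob}
\lambda_{N+1}(g^p)=\lambda_N(g)^p.
\end{equation}
Below, $O(1)$ denotes a quantity bounded independently of $N$.

\begin{lem}\label{l:estimates}
Let $g,g'$ be cocycles of positive even degree, and $h$ a cochain of odd degree.
\begin{enumerate}[$($a$)$]
\item $\lambda_N(g)$ involves only monomials $s^a$ with $a\in p^{N+1}\Zp$.
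\item $\nu(\lambda_N(dh))\geq(p-1)p^N-O(1)$.
\item $\nu\bigl(\lambda_N(g\cup g')-\lambda_N(g)\lambda_N(g')\bigr)\geq(p-2)p^N-O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_N=\operatorname{Spec}\bF_p[y]/(y^{p^N})$ be the $N$th Frobenius kernel of $\bG_a$. Modulo the $y_j^{p^{N+1}}$, the complex $C^\bullet$ is the Hochschild complex of $G_{N+1}$ with coefficients in $T_R$. The image of $\pr_N$ in it is the Hochschild complex of $\alpha_p=G_{N+1}/G_N$ with coefficients in $\pr_N(T_R)$.

An $\alpha_p$-module is a module over $\bF_p[\delta]/(\delta^p)$; here $\delta=\partial_{p^N}$. Up to the sign $(-1)^i$, the functional $\lambda_N$ evaluates a bar cochain at $(\delta^{p-1},\delta,\dots,\delta^{p-1},\delta)$. Adjacent entries have product zero. Hence $\delta\lambda_N(g)=0$, which is (a). Likewise $\lambda_N(dh)$ is $\pm\delta^{p-1}$ applied to a coefficient of $\pr_N(h)$, which gives (b).

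Put $\cO_N=\pr_N(\cO)$. The evaluations just described come from a map from the periodic resolution to the bar resolution. Therefore $\lambda_N$ induces isomorphisms
\begin{equation}\label{e:periodic}
H^{2i}(\alpha_p,\cO_N)\cong\ker(\delta|\cO_N)/\delta^{p-1}\cO_N\qquad(i>0).
\end{equation}
They respect products. Indeed, if $u\in H^2(\alpha_p,\bF_p)$ has $\lambda_N(u)=1$, the inverse of \eqref{e:periodic} is $x\mapsto xu^i$.

We prove (c). The monomials $s^a$ with $a\in p^{N+1}\Zp$ are $G_{N+1}$-invariant, and their exponents are dense in $\mathbb R$. Multiplying by such a monomial of valuation $O(1)$, we may assume that $g,g'$ are cocycles of $G_{N+1}$ with coefficients in $\cO$. Choose another such monomial $\zeta$ with $p^N\leq\nu(\zeta)\leq p^N+1$, and put
\[ M=\bigoplus_{0\leq j<p^N}\zeta s^j\cO_N. \]
This is a $G_{N+1}$-module, and $\zeta\cO\subset M\subset\cO$. The polynomials in $s$ of degree $<p^N$ form the regular representation of $G_N$. So $M$ is $G_N$-acyclic, with invariants $\zeta\cO_N$, and all of $H^*(G_{N+1},M)$ is inflated from $\alpha_p$.

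It follows that $\zeta g$ is cohomologous over $\cO$ to a cocycle $g_0$ fixed by $\pr_N$. In $H^*(\alpha_p,\cO_N)$ we then have
\[ \zeta\pr_N(g\cup g')=g_0\cup\pr_N(g')=\zeta\pr_N(g)\cup\pr_N(g'). \]
By \eqref{e:periodic}, the difference in (c), multiplied by $\zeta$, lies in $\delta^{p-1}\cO_N$. Elements of the latter have $\nu\geq(p-1)p^N$.
\end{proof}

\section{Construction of the reciprocity map}

\subsection{Herbrand functions}
We recall the description of the Herbrand function by the ramification polygon (see the appendix to \cite{Del84}). Let $k((x))/k((\varpi))$ be separable of degree $N$, with $\varpi=a(x)$, and write
\[ a(x(1+Y))/a(x)=1+\sum_{i\geq1}a_iY^i. \]
By Weierstrass preparation, $a(Z)-\varpi$ is a unit times the minimal polynomial of $x$. Consequently
\begin{equation}\label{e:herbrand}
N\varphi(j)=\min_{i\geq1}\bigl(\ord_x(a_i)+ij\bigr)\qquad(j\geq0).
\end{equation}
Let $j_0$ be the least $j\geq0$ at which $i=1$ attains the minimum. Then $\varphi(j_0)$ is the largest upper break of the Galois closure. If the extension is Galois, $j_0$ is its largest lower break, an integer.

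\subsection{Coverings of bounded depth}
Let $B=R((t^{1/e}))$, and let $L$ be a Galois \'etale $B$-algebra with finite group $\Gamma$. A $k$-point $z$ of $\operatorname{Spec}R$ gives an algebra $L_z$ over $k((t^{1/e}))$, and so a homomorphism $P\to\Gamma$ up to conjugacy. Assume that all these homomorphisms are trivial on $P^r$. Since $L/B$ is \'etale, Taylor expansion extends uniquely to a homomorphism $L\to L[[y]]$ which is the identity modulo $y$. The extension commutes with $\Gamma$ and with specialization.

\begin{lem}\label{l:bounded}
Taylor expansion maps $L$ into $L\otimes_BC^1$.
\end{lem}

\begin{proof}
First consider a factor $k((x))$ of some $L_z$, with $\varpi=t^{1/e}=a(x)$. The expansion of $x$ is $x(1+Y)$, where
\[ \sum_{i\geq1} a_iY^i=(1+y/s)^{-1/er}-1. \]
Substitute $Y=x^{j_0}Y_1$ and divide by $a_1x^{j_0}$. The left side becomes $Y_1$ plus higher powers of $Y_1$ with integral coefficients. The right side lies in $yk[[x,y]]$, because $\ord_x(a_1x^{j_0})=N\varphi(j_0)\leq Ner=\ord_x(s^{-1})$. Hence $Y_1\in yk[[x,y]]$, and all the $\partial_j$ preserve $k[[x]]$.

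Now choose generators $\theta_1,\dots,\theta_m$ of the $B$-module $L$ which are integral over $R[[t^{1/e}]]$. Every specialization of $\Tr_{L/B}(\theta_a\partial_j\theta_b)$ is integral, so this trace lies in $R[[t^{1/e}]]$. The trace form is perfect, so there are $\theta_a^*\in L$ with $\theta=\sum_a\Tr(\theta_a\theta)\theta_a^*$ for all $\theta\in L$. Applying this to $\theta=\partial_j\theta_b$ proves the lemma.
\end{proof}

\subsection{The definition}\label{ss:definition}
By Lemma \ref{l:bounded}, $L\otimes_BC^\bullet$ is a cosimplicial ring with an action of $\Gamma$. Each term is a Galois algebra over $C^n$, so it is $\Gamma$-acyclic with invariants $C^n$. Thus $C^\bullet$ is quasi-isomorphic, as a differential graded ring, to the total complex of $\Gamma$-cochains with values in $L\otimes_BC^\bullet$. The inclusion of the constants $\bF_p$ gives a ring homomorphism
\[ H^*(\Gamma,\bF_p)\longrightarrow H^*(C^\bullet). \]
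Its image is fixed by the $p$th power map, since that map acts on the whole construction.

Let $x\in H^{2i}(\Gamma,\bF_p)$ with $i>0$, and let $g\in C^{2i}$ represent its image. Put
\[ \rho(x)=\lambda_N(g)^{1/p^{N+1}}\pmod{\nu\geq\kappa},\qquad N\gg0. \]
By Lemma \ref{l:estimates}(a), the root is a series in a root of $t$ of order prime to $p$ and independent of $N$, with coefficients in the perfection of $R$. Its valuation is at least $-O(1)/p^{N+1}$, so it is integral for large $N$. By (b), it is independent of $g$ modulo $\nu\geq\kappa$ for large $N$. As $g^p-g$ is a coboundary, (b) and \eqref{e:frob} show that it is also independent of large $N$. It is additive in $x$, and by (c) it is multiplicative. This is where $\kappa<1-2/p$ is used.

Define
\[ \rec_L(x)=(\epsilon rs)^i\rho(x), \]
where the factor $r$ is read in $\bF_p^\times$, and $\epsilon=\pm1$ is fixed in Proposition \ref{p:degree-two}. In degree zero let $\rec_L$ be the inclusion of $\bF_p$. The construction is compatible with enlarging $e$, with homomorphisms $\Gamma\to\Gamma'$, and with homomorphisms of rings $R$.

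The absolute Galois group of $T_k$ is $P$. Taking $R=k$ and passing to the limit over $L$, we obtain the homomorphism $\rec$ of Theorem A. For general $R$, compatibility with specialization gives
\begin{equation}\label{e:specialization}
\rec_L(x)(z)=\rec(x_z),
\end{equation}
where $x_z$ is the pullback of $x$ along the homomorphism $P/P^r\to\Gamma$ attached to $L_z$.

\subsection{Degree two}

\begin{prop}\label{p:degree-two}
For one choice of the sign $\epsilon$, we have $\rec(c_1(\chi))=b(\chi)$ for all characters $\chi$ of $P/P^r$.
\end{prop}

\begin{proof}
All signs in this proof are independent of $\chi$. We use the Schmid--Witt description of characters and of the residue symbol; see \cite{KW18}. Both sides of the identity are additive in $\chi$. The characters of depth $<r$ are generated by the Artin--Schreier--Witt characters $\chi_z$ of the Teichm\"uller vectors $[f]\in W_m(T)$, where
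\[ f=zs^\alpha,\qquad z\in k,\quad \alpha\in\Zp^\times,\quad 0<\alpha p^{m-1}<1. \]

The residue formula expresses $\chi_z(1+x)$ through $\Res\bigl(\tilde f^{p^{m-1}}d\log(1+\tilde x)\bigr)$ modulo $p^m$, where tildes denote termwise lifts to characteristic zero. If $v(x)>r/2$, one may replace $d\log(1+\tilde x)$ by $d\tilde x$. Integration by parts then gives
\[ b(\chi_z)=\pm rsh,\qquad\text{where } h=\alpha f^{p^{m-1}}/s. \]
We must show that $\rho(c_1(\chi_z))=\pm h$.

Work over $R=\bF_p[z]$, with the covering $\mathsf F\mathbf x-\mathbf x=[f]$, where $\mathsf F$ is the Witt vector Frobenius. Its class in $H^1(\Gamma,\bZ/p^m)$ maps, up to sign, to the class of
\[ \mathbf x(s+y)-\mathbf x(s)=-\sum_{j\geq0}\mathsf F^j\Delta\in W_m(C^1),\qquad \Delta=[f(s+y)]-[f(s)]. \]
The class $c_1$ is the Bockstein for $\bZ/p^{m+1}\to\bZ/p^m$. So a cocycle $g\in C^2$ representing $\pm c_1$ is obtained by appending a zero to this Witt vector, applying $d$, and taking the last component.

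Let $S\subset C^\bullet$ consist of the series, with coefficients in $\bF_p$, in the monomials $f^d(y/s)^J$ with $0\leq d\leq p^{m-1}|J|$. It is a cosimplicial subring. The monomials with $d<p^{m-1}|J|$ span an ideal $S'$, and the substitution $s\mapsto s+y_1$ has no effect modulo $S'$.

The $i$th component of $\Delta$ is $f^{p^i}$ times a power series in $y/s$ beginning with $\alpha y/s$. Therefore $g\in S$, and $\Delta\equiv(0,\dots,0,hy)$ modulo $S'$. Put $H(y)=\sum_{j\geq0}(hy)^{p^j}$, an additive series. Then
\[ g\equiv\pm\sum_{i=1}^{p-1}\frac1p\binom pi H(y_1)^iH(y_2)^{p-i}\pmod{S'}. \]
The coefficient of $(y_1^{p-1}y_2)^{p^N}$ in the sum is $h^{p^{N+1}}$. Using Lemma \ref{l:estimates}(a), we find that
\[ \rho(c_1(\chi_z))=\pm h+s^{-1}\sum_{0\leq d<p^{m-1}}e_dz^ds^{\alpha d}\qquad(e_d\in\bF_p). \]

This expression is additive in $z$ modulo $\nu\geq\kappa$, since $[z]+[z']-[z+z']\in pW(k)$ and $c_1$ is taken modulo $p$. So only powers of $p$ can occur as $d$ in the terms with $\nu<\kappa$. But for $d\leq p^{m-2}$ we have $\nu(s^{\alpha d-1})>1-1/p>\kappa$. The sum therefore vanishes modulo $\nu\geq\kappa$.
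\end{proof}

\part{A splitting principle for wild inertia}

\section{Brauer induction and the Fourier transform}

In this part, slopes are normalized with respect to the local field under discussion.

\subsection{An induction lemma}

\begin{lem}\label{l:brauer}
Let $F$ be a Laurent series field over $k$ or over a finite field, with absolute Galois group $G_F$. Let $W$ be a representation of $G_F$ with finite image and a single slope $\lambda>0$. Then $W$ is a $\bZ$-linear combination of representations $\Ind_{E/F}\xi$, where $G_F^\lambda\subset G_E$ and the character $\xi$ is nontrivial on $G_F^\lambda$ and trivial on $G_F^{\lambda+}$. If the residue field is $k$, the degrees $[E:F]$ can be taken to exceed any given bound.
\end{lem}

\begin{proof}
Let $\Gamma$ be a finite quotient of $G_F/G_F^{\lambda+}$ through which $W$ factors. The subgroup $Z=\Gamma^\lambda$ is abelian and normal. By Brauer's theorem for $\Gamma/Z$, we can write $1=\sum n_i\Ind_{H_i}^\Gamma\eta_i$, with $H_i/Z$ nilpotent and $\eta_i$ trivial on $Z$. Multiply this identity by $W$. Each irreducible representation of $H_i$ is induced from a character of a subgroup containing $Z$ \cite[Thm.~6.22]{Isa76}. The characters which occur are nontrivial on $Z$, because $W^Z=0$.

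Suppose $F=k((\varpi))$, and let $d=p^f-1$ be large. The extension $\theta^{p^f}-\theta=\varpi^{-1/d}$ has group $\bF_{p^f}\rtimes\bF_{p^f}^\times$ and largest break $1/d<\lambda$. We may arrange that this group is a quotient of $\Gamma/Z$. Its nilpotent subgroups have index at least $d$, and so the $H_i$ do too.
\end{proof}

\subsection{Results of Laumon}\label{ss:laumon}
Let $u,w$ be dual coordinates on affine lines over $k$, and write $\cL(f)$ for the Artin--Schreier sheaf of a function $f$. We use the following facts from \cite[\S\S2.3--2.4]{Lau87}; see also \cite[Ch.~7]{Kat90}.

\begin{enumerate}[(F1)]
\item The local Fourier transform $\fF$ from $u=\infty$ to $w=\infty$ is exact and kills slopes $\leq1$. It is an equivalence between the categories of representations with slopes $>1$. It takes dimension $N$ and single slope $1+n/N$ to dimension $n$ and single slope $1+N/n$.
\item Let $\cH$ be a middle extension sheaf on the $u$-line, with monodromy $\cH_\infty$ at infinity. The monodromy at $w=\infty$ of $w\mapsto H^1_c(\bA^1,\cH\otimes\cL(uw))$ is
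\[ \fF(\cH_\infty)\oplus\bigoplus_{u_0}V_{u_0}\otimes\cL(u_0w), \]
where $u_0$ runs over the finite singularities of $\cH$. Each $V_{u_0}$ has slopes $<1$, and is tame if $\cH$ is tame at $u_0$.
\item The monodromy at $w=0$ is tame if the part of $\cH_\infty$ of slopes $<1$ is tame.
\end{enumerate}

We also use Deligne's semicontinuity theorem \cite{Lau81}, in the following form. Let $Z$ be a smooth variety. If a lisse sheaf on $\bG_m\times Z$ has constant fiberwise Swan conductors at $0$ and $\infty$, then its direct images with compact support on $Z$ are lisse.

\section{Proof of Theorem B}

A character of $P/P^r$ extends to a rank one sheaf on the $w$-line for suitable $e$, so it is $\cG(0)$ for a constant splitting family. Let $\tau$ be any nontrivial irreducible representation of $P/P^r$.

\subsection*{Step 1: Reduction to a monomial representation}
For $e$ sufficiently divisible, $\tau$ extends to a representation with finite image of the Galois group of $k((1/w))$, where $w=t^{-1/e}$, whose slope $\mu$ satisfies $1<\mu<er$. By (F1) this extension is $\fF(W)$, with $W$ irreducible of slope $\lambda=\mu/(\mu-1)$. The extension descends to a finite constant field, and therefore so does $W$. By Grothendieck's monodromy theorem, $W$ has finite image.

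By Lemma \ref{l:brauer}, it suffices to treat $\fF(\Ind\xi)$, where $\xi$ is a character as in the lemma and the degree $N$ of $E$ is as large as we wish. Write $E=k((1/x))$ and $u=a(x)$, a Laurent series of degree $N$. Let $m\geq1$ be the Swan conductor of $\xi$. Let $d_i$ be the degree in $x$ of the coefficient of $Y^i$ in $a(x(1+Y))$. Thus $d_1=\deg(xa')\leq N$.

Formula \eqref{e:herbrand} becomes $N\varphi(j)=\min_i(N-d_i+ij)$, since inverting the variables does not change the polygon. We have $\varphi(m)=\lambda$, and $\lambda$ exceeds the largest break of $E$. Hence
\begin{equation}\label{e:polygon}
n:=m-d_1=N(\lambda-1),\qquad d_i<d_1+(i-1)m\quad(i\geq2).
\end{equation}
In particular $\mu=1+N/n$ and $m\leq N\lambda$.

\subsection*{Step 2: Globalization}
By Hensel's lemma, altering $a$ in sufficiently negative degrees amounts to changing the uniformizer of $E$. We may therefore assume that:
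\begin{itemize}
\item $a$ is a Laurent polynomial with a pole at $0$ of order $N_0>|d_1|$, where $p\nmid N_0$;
\item the zeros of $a'$ on $\bG_m$ are simple.
\end{itemize}
For the second condition, add a general linear combination of $x^{-j}$ and $x^{-j-1}$, where $j$ is large, $p\nmid j(j+1)$ and $j+1<N_0$. The combinations which produce a multiple zero are parametrized by that zero, so they form a set of dimension at most one.

Extend $\xi$ to a rank one sheaf of finite order on $\bG_m$, tame at $0$. All these data are defined over a finite field.

\subsection*{Step 3: The deformation}
Choose a prime number $n'$ with
\[ \frac{\mu}{er}\,n<n'<n,\qquad n'\nmid pNm,\qquad n'\not\equiv m\pmod p. \]
This is possible for large $N$. Since $p$ is odd, some nonzero class modulo $p$ differs from $m$. The number of primes of that class in the interval tends to infinity, and at most two of them divide $Nm=O(n^2)$. Put
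\[ M=m-n',\qquad a_z(x)=a(x)+zx^M. \]
Then $p\nmid M$ and $d_1<M\leq N+n-n'$. Also $M\neq N$, since $p\nmid N$ implies $d_1=N$.

Let $z\neq0$. The degree of $a_z$ is $N'=\max(N,M)$. The numbers $d_i'$ attached to $a_z$ satisfy $d'_1=M$ and, by \eqref{e:polygon},
\[ d_i'\leq\max(d_i,M)<M+(i-1)m\qquad(i\geq2). \]
So $m$ lies beyond the last vertex of the Herbrand function of $a_z$ at $x=\infty$. Let $W_z$ be the representation induced from $\xi$ along $a_z$ at that point. It has dimension $N'$ and the single slope $1+n'/N'$.

By (F1), $\fF(W_z)$ has dimension $n'$ and the single slope
\begin{equation}\label{e:slope}
1+N'/n'\leq(N+n)/n'=\mu n/n'<er.
\end{equation}
The prime $n'$ does not divide $N'$, so $\fF(W_z)$ is irreducible, by integrality of Swan conductors. The irreducible constituents of its restriction to $P$ have a common dimension, which is a power of $p$ dividing $n'$. They are therefore characters.

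\subsection*{Step 4: The family}
Let $\cG$ be the first direct image with compact support of $\xi\otimes\cL(wa_z(x))$ along the variable $x\in\bG_m$. It is a sheaf on $\{w\neq0\}\times\bA^1$.

The Swan conductor at $x=0$ is always $N_0$. The one at $x=\infty$ is always $m$. Indeed, $W_z$ has slope $>1$ for every $z$, including $z=0$, so twisting by $\cL(wu)$ does not change its conductor. Hence $\cG$ is lisse.

Its fiber over $z$ is the Fourier transform of $a_{z*}\xi$. The monodromy of $a_{z*}\xi$ at infinity is the sum of $W_z$ and a tame representation coming from $x=0$. Condition (i) for a splitting family follows from (F3). Condition (ii) follows from (F2), \eqref{e:slope} and $1<\mu<er$.

Whenever $a_z'$ has only simple zeros on $\bG_m$, the sheaf $a_{z*}\xi$ is tame at its finite singularities, as $p$ is odd. In that case (F2) gives
\begin{equation}\label{e:fiber}
\cG(z)\cong\fF(W_z)|_P\oplus(\text{a sum of characters}).
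\end{equation}
This applies to $z=0$ by Step 2. The function $xa'(x)/x^M$ has a zero on $\bG_m$, since it is not a monomial, and that zero is simple. So the function is separable and has finitely many critical values. Thus \eqref{e:fiber} holds for almost all $z$, and Step 3 gives condition (iii).

We conclude that $\cG$ is a splitting family. By \eqref{e:fiber}, the representation $\fF(\Ind\xi)|_P$ differs from $\cG(0)$ by a sum of characters of depth $<r$. This proves Theorem B. \qed

\part{Chern classes and the correspondence}

\section{Local constants}\label{s:constants}

\subsection{The element of Deligne and Henniart}
For $u>0$ let $U^u\subset T^\times$ be the group of $x$ with $v(x-1)\geq u$. Say that a representation has \emph{pure depth $r$} if it is trivial on $P^{r+}$ and has no $P^r$-invariants. The following lemma is essentially contained in \cite{DH81}. We include a proof because we need compatibility with tame extensions at this precision.

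\begin{lem}\label{l:DH}
Let $F\subset T$ be finite over $K$, and let $W$ be a semisimple representation of $\cW_F$ of pure depth $r$. There is $b(W)\in F^\times$ such that
\[ \varepsilon(W\otimes\eta,\psi_F)=\eta(b(W))^{-1}\varepsilon(W,\psi_F) \]
for all characters $\eta$ of $F^\times$ trivial on $F^\times\cap U^{r/2}$. Its class in $T^\times/U^{r/2}$ depends only on $W|_P$, and is multiplicative in $W$.
\end{lem}

\begin{proof}
Let $\xi$ be a character of Swan conductor $m>0$ of a finite separable extension $E$ of $F$. Define $b(\xi)$ by $\xi(1+x)=\psi_E(b(\xi)x)$ for $\ord_E(x)>m/2$. The Gauss sum of $\xi$ is concentrated on the coset of $b(\xi)$ modulo units of level $\lceil m/2\rceil$. So twisting by a character $\eta'$ of Swan conductor $<m/2$ multiplies the local constant by $\eta'(b(\xi))^{-1}$.

Unramified twists of the constituents of $W$ do not affect the assertion, so we may assume that $W$ has finite image. Write $W=\sum n_i\Ind_{E_i/F}\xi_i$ as in Lemma \ref{l:brauer}. The inverse Herbrand function is convex and vanishes at $0$. Hence the Swan conductor of $\eta\circ N_{E_i/F}$ is less than half that of $\xi_i$. By inductivity of local constants we can take
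\[ b(W)=\prod_iN_{E_i/F}(b(\xi_i))^{n_i}. \]
The defining property determines $b(W)$ modulo $U^{r/2}$, and shows that it is multiplicative.

If $E'/E$ is tame and $x\in E'$ has $\ord_E(x)>m/2$, then $N_{E'/E}(1+x)\equiv1+\Tr_{E'/E}(x)$ modulo terms of order $>m$. Thus $b(\xi\circ N_{E'/E})=b(\xi)$. By Mackey's formula, $b(W)$ is unchanged when $F$ is enlarged inside $T$. Finally, two representations with the same restriction to $P$ agree over a larger $F$, up to unramified twists of their constituents.
\end{proof}

\subsection{Formulation of Theorem C}
For $x\in T^\times$, let $\langle x\rangle$ be the quotient of $x$ by its leading monomial. For $\gamma\in k^\times$, let $\chi_\gamma$ be the Artin--Schreier character of that constant multiple of $s$ for which $b(\chi_\gamma)=\gamma s$. It has pure depth $r$. For a representation $\tau$ of $P/P^r$ of dimension $n$, put
\[ Q_\tau(X)=\sum_{i=0}^n\rec(c_i(\tau))X^{n-i}. \]

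\begin{thmc}
For every such $\tau$ and every $\gamma\in k^\times$,
\[ \langle b(\tau\otimes\chi_\gamma)\rangle\equiv(\gamma s)^{-n}Q_\tau(\gamma s)\pmod{v\geq\kappa r}. \]
\end{thmc}

\section{Proof of Theorem C}

\subsection{Reduction to a family}
Both sides are multiplicative in $\tau$, the right side by the Whitney formula, and the left side is a unit. If $\tau$ is a character, both sides equal $1+b(\tau)/\gamma s$, by Proposition \ref{p:degree-two}. So the theorem holds for sums of characters.

By Theorem B it remains to treat $\tau=\cG(0)$, for a splitting family $\cG$ of rank $n$ over a finite field $k_1$. We are free to enlarge $k_1$, and to replace $w$ by a root of order prime to $p$. We assume that $k_1$ contains $\bF_q$ and $\gamma$, and that $s\in F=k_1((1/w))$.

\subsection{The sheaf given by Chern classes}
Reduce a lattice in $\cG$ modulo the maximal ideal of its coefficient ring. The result has a finite monodromy group $\Gamma$, and gives a Galois algebra $L$ over $k_1[z]((1/w))$ to which \S\ref{ss:definition} applies. Let $c_i\in H^{2i}(\Gamma,\bF_p)$ be the Chern classes of the Brauer lift of this modular representation. The Brauer lift is a virtual complex representation of $\Gamma$, and since $\ell\neq p$ its pullback to $P$ at the point $z$ is $\cG(z)$. By \eqref{e:specialization}, the element
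\[ \mathbf q=\sum_{i=0}^n\rec_L(c_i)(\gamma s)^{-i} \]
specializes to $(\gamma s)^{-n}Q_{\cG(z)}(\gamma s)$ at every $z\in k$.

After enlarging $e$, we may view $\mathbf q$ as a polynomial in $1/w$ whose coefficients lie in the perfection of $k_1[z]$. Its constant term is $1$ at almost all $z$, by condition (iii), and so equals $1$. Thus $\mathbf q$ is a morphism from the perfection of $\bA^1$ to the unipotent group $\mathbf U$ over $k_1$ of principal units modulo $v\geq\kappa r$.

Let $\eta$ be a character of $\mathbf U(k_1)$. Pulling back the corresponding Lang sheaf, we obtain a lisse sheaf $\cM$ of rank one on $\bA^1$. We normalize it so that its Frobenius eigenvalue at a closed point $z$ is $\eta(N\mathbf q(z))^{-1}$, where $N$ is the norm from $k_1(z)$ to $k_1$.

\subsection{The sheaf given by local constants}
Extend $\eta$ to a character of $F^\times$ trivial on $k_1^\times$ and on $w$. By class field theory for $k_1(w)$, it is the local character at infinity of a lisse sheaf $\cL_\eta$ on the $w$-line, with trivial Frobenius at $w=0$. Let $\cG'$ be the tensor product of $\cG$ with the Artin--Schreier sheaf defining $\chi_\gamma$.

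The fibers of both $\cG'$ and $\cG'\otimes\cL_\eta$ are tame at $0$ and have the single slope $er$ at $\infty$. Their cohomology with compact support is therefore concentrated in degree one, and is lisse in $z$. With $f$ the projection to the $z$-line, put
\[ \cN=\det R^1f_!(\cG'\otimes\cL_\eta)\otimes(\det R^1f_!\cG')^{-1}. \]

Laumon's product formula \cite[Thm.~3.2.1.1]{Lau87} expresses the determinant of minus Frobenius on $H^1_c$ as a product of local constants, times a factor depending only on the rank and the constant field. Apply it with the form $dt/t=-e\,dw/w$, which has no zeros or poles on $\bG_m$. The factors at $w=0$ for the two sheaves are equal. The factors at $\infty$ are the local constants of Lemma \ref{l:DH}. That lemma applies to $\eta\circ N$ because $\kappa\leq1/2$. So the Frobenius eigenvalue of $\cN$ at $z$ is
\[ \eta\bigl(N\langle b(\cG(z)\otimes\chi_\gamma)\rangle\bigr)^{-1}. \]

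\subsection{Conclusion}
For almost all $z$ the representation $\cG(z)$ is a sum of characters, and then the eigenvalues of $\cM$ and $\cN$ agree. Both sheaves are lisse on all of $\bA^1$, so they are isomorphic by the Chebotarev density theorem. At $z=0$ this gives
\[ \eta(\mathbf q(0))=\eta\bigl(\langle b(\cG(0)\otimes\chi_\gamma)\rangle\bigr). \]
Since $\eta$ was an arbitrary character of $\mathbf U(k_1)$, Theorem C follows. \qed

\section{Proof of Theorem A}

The homomorphism $\rec$ and its value on characters were obtained in Part 1. In depth zero both polynomials in the theorem are $X^n$, so we assume that $\pi$ has positive depth.

\subsection{The theorem over a large tame extension}
Let $F\subset T$ be a finite extension of $K$ which contains $s$ and whose residue field has more than $n$ elements. Depths are still measured by $v$.

\begin{lem}\label{l:large}
Let $\pi'$ be a supercuspidal representation of $GL_d(F)$ of positive depth $<r$, where $d\leq n$. Let $\sigma'$ be its parameter and $[\fa,l,0,\beta']$ a stratum underlying a simple character of $\pi'$. Then $Q_{\sigma'}(X)\equiv\det(X+\beta')$.
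\end{lem}

\begin{proof}
Let $\gamma$ be a nonzero constant in $F$, and put $\delta=\beta'+\gamma s$. Let $\fP$ be the radical of $\fa$. Write $s\fa=\fP^{-M}$, so that $M>l$, and put $j=\lfloor M/2\rfloor+1$. A simple character restricts to $1+x\mapsto\psi_F(\tr\beta'x)$ on $1+\fP^{\lfloor l/2\rfloor+1}$ \cite[\S3.2]{BK93}. Hence the twist $\chi_\gamma\pi'$ contains the character $\psi_F(\tr\delta x)$ of $1+\fP^j$.

Let $\Phi$ be the inverse of this character, extended by zero to $M_d(F)$, and let $\eta$ be as in Lemma \ref{l:DH}. The operator $\int\Phi(g)(\eta\chi_\gamma\pi')(g)\,dg$ is nonzero and independent of $\eta$. The Fourier transform of $\Phi$ is supported on
\[ \delta+\fP^{1-j}=\delta(1+\fP^{\lceil M/2\rceil}), \]
where $\eta\circ\det$ is constant. The $L$-factors are trivial, so the functional equation of \cite{GJ72} gives
\[ \varepsilon(\eta\chi_\gamma\pi',\psi_F)=\eta(\det\delta)^{-1}\varepsilon(\chi_\gamma\pi',\psi_F). \]

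The correspondence preserves local constants and twists. Therefore $b(\sigma'\otimes\chi_\gamma)\equiv\det\delta$ modulo $U^{r/2}$. The leading monomial of $\det\delta$ is $(\gamma s)^d$, and Theorem C gives $Q_{\sigma'}(\gamma s)=\det(\gamma s+\beta')$ in $A^d$. This holds for at least $d$ distinct constants $\gamma$. Their Vandermonde matrix is invertible over $k$, so the two monic polynomials are congruent.
\end{proof}

\subsection{Descent}
We have $\sigma|_P=m\sum_{\alpha\in\Omega}\alpha$ for some $m\geq1$, where $\Omega$ is a $\cW_K$-orbit of irreducible representations of $P$. Enlarge $F$ so that every $\alpha\in\Omega$ extends to a representation $\tilde\alpha$ of $\cW_F$. Let $\Theta$ be the endo-class of the simple character of $\pi$, and let $f$ be the minimal polynomial of $\beta$ over $K$. We use the following results of Bushnell and Henniart.

\begin{enumerate}
\item Each endo-class over $F$ is a lift of a unique endo-class over $K$. The lifts of $\Theta$ correspond bijectively to the irreducible factors of $f$ over $F$. The lift belonging to a factor is realized on simple strata whose element has that factor as its minimal polynomial (\cite[\S9]{BH96}, \cite[\S2]{BH14a}).
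\item The correspondence induces a bijection from $\cW_F$-orbits of irreducible representations of $P$ to endo-classes over $F$, and likewise over $K$. The class of $\alpha$ over $F$ is a lift of its class over $K$. It has degree $\dim\alpha$ when $\cW_F$ fixes $\alpha$ \cite[\S\S6.1--6.3]{BH14a}.
\item In a given general linear group, the m-simple characters in one endo-class are conjugate \cite{BH14a}. These are the simple characters which occur in supercuspidal representations.
\end{enumerate}

By (1) and (2), the irreducible factors of $f$ over $F$ can be indexed as $f_\alpha$, $\alpha\in\Omega$, with $\deg f_\alpha=\dim\alpha$. By (3), the supercuspidal representation with parameter $\tilde\alpha$ contains a simple character attached to an element $\beta_\alpha$ with characteristic polynomial $f_\alpha$. Lemma \ref{l:large} now gives
\[ Q_\sigma(X)=\prod_{\alpha}Q_\alpha(X)^m\equiv\prod_\alpha\det(X+\beta_\alpha)^m=(-1)^nf(-X)^m. \]
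The last polynomial has degree $n$, so it is $\det(X+\beta)$. This completes the proof of Theorem A. \qed

\subsection{Consequences}

\begin{cor}\label{c:functoriality}
For $1\leq j\leq h$, let $\pi_j$ be a supercuspidal representation of $GL_{n_j}(K)$ of depth $<r$, with parameter $\sigma_j$ and stratum element $\beta_j$. Let $\varrho\colon\prod_jGL_{n_j}\to GL_N$ be a homomorphism of group schemes over $\bZ$. Let $\beta'_1,\beta_2',\dots$ be stratum elements for the supercuspidal support of the representation with parameter $\varrho\circ(\sigma_1,\dots,\sigma_h)$. Then
\[ \prod_a\det(X+\beta'_a)\equiv\det\bigl(X+d\varrho(\beta_1,\dots,\beta_h)\bigr). \]
\end{cor}

\begin{proof}
Express the elementary symmetric functions of the weights of $\varrho$ as integral polynomials in the elementary symmetric functions of the $h$ sets of variables. These weighted homogeneous polynomials compute the Chern classes of $\varrho\circ(\sigma_j)$ from those of the $\sigma_j$. They also compute the characteristic polynomial of $d\varrho(\beta_j)$ from those of the $\beta_j$. Apply the ring homomorphism $\rec$, and then Theorem A to the $\pi_j$ and to each member of the supercuspidal support.
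\end{proof}

\begin{cor}\label{c:carayol}
Let $p\geq5$ and $\kappa=1/2$. Suppose that the Swan conductor $l>0$ of $\sigma$ is prime to $n$, and that $r>l/n$ is sufficiently close to $l/n$. Then $\rec(c_i(\sigma))$ has a representative $b_i\in K$. For any choice of these representatives, $\pi$ contains the character $1+x\mapsto\psi(\tr\tilde\beta x)$ of $1+\fP^{\lfloor l/2\rfloor+1}$. Here $\tilde\beta$ is the companion matrix with
\[ \det(X+\tilde\beta)=X^n+b_1X^{n-1}+\dots+b_n, \]
and $\fP$ is the radical of the hereditary order normalized by $K[\tilde\beta]^\times$.
\end{cor}

\begin{proof}
We have $v(\beta)=-l/n$, so $K[\beta]$ is totally ramified of degree $n$. The basis $1,\beta,\dots,\beta^{n-1}$ splits its chain of fractional ideals, which defines $\fa$. Let $e_i$ be the coefficients of $\det(X+\beta)$. By Theorem A, they represent the $\rec(c_i(\sigma))$, and so $v(b_i-e_i)\geq-(i-\frac12)r$. These valuations are integers. For $r$ close to $l/n$ they are therefore at least $-(i-\frac12)l/n$.

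In the chosen basis, $\tilde\beta-\beta$ kills $1,\dots,\beta^{n-2}$ and sends $\beta^{n-1}$ to $\sum\pm(b_i-e_i)\beta^{n-i}$. It thus lowers valuations by at most $l/2n$, that is, it lies in $\fP^{-\lfloor l/2\rfloor}$. So $\beta$ and $\tilde\beta$ define the same order and the same character.
\end{proof}

\begin{rem}
Let $\widehat G$ be a connected complex reductive group, with maximal torus $\widehat T$ and Weyl group $W$, for which $p$ is not a torsion prime. By Borel's theorem, $H^*(B\widehat G,\Zp)$ is the ring of $W$-invariants in the symmetric algebra of $X^*(\widehat T)\otimes\Zp$. Composition with $\rec$ therefore attaches a point of the Chevalley quotient, with values in $A$, to every homomorphism $P/P^r\to\widehat G$ with open kernel. This holds even when the image normalizes no maximal torus. It is natural to ask whether this point always describes the strata in the corresponding $L$-packet. Theorem A answers the question for $GL_n$; we have not proved it for other groups.
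\end{rem}

\end{document}
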